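# Calderón's problem for $C^\alpha$ conductivities, $\alpha>1/2$, on arbitrary bounded open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dirichlet-to-Neumann map determines a scalar $C^\alpha$ conductivity, with logarithmic stability, for every $\alpha>1/2$. This holds in every dimension $n\ge2$ and on every bounded open set, and the constants depend on the set only through its diameter. In dimensions $n\ge 3$, uniqueness on the Hölder scale was known for $\alpha>\sqrt3-1$ on Lipschitz domains.

## 1. Results

Let $\Omega\subset\mathbb R^n$, $n\ge2$, be bounded and open. Give $\mathcal B=H^1(\Omega)/H^1_0(\Omega)$ the quotient norm. Let $\gamma$ be measurable and bounded between positive constants. Each class $f\in\mathcal B$ contains exactly one solution $u_f$ of $\nabla\cdot\gamma\nabla u=0$. The Dirichlet-to-Neumann map $\Lambda_\gamma:\mathcal B\to\mathcal B'$ is
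$$\langle\Lambda_\gamma f,g\rangle=\int_\Omega\gamma\nabla u_f\cdot\nabla g .$$
On Lipschitz domains this is the usual map. On the extension domains of Claret, Hinz and Rozanova-Pierrat [1], it is their Poincaré–Steklov operator, with the same norm.

**Theorem 1.** Let $1/2<\alpha\le1$ and $0<\delta<\frac{(2\alpha-1)^2}{4(n+\alpha)}$. Let $\Omega\subset\mathbb R^n$ be any open set of diameter at most $R_0$. Suppose that
$$M^{-1}\le\gamma_j\le M,\qquad|\gamma_j(x)-\gamma_j(x')|\le M|x-x'|^\alpha\qquad(x,x'\in\Omega,\ j=1,2),$$
and put $\varepsilon=\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|$. If $\varepsilon=0$, then $\gamma_1=\gamma_2$. In general,
$$\|\gamma_1-\gamma_2\|_{L^\infty(\Omega)}\le C\big(\log(2+1/\varepsilon)\big)^{-\delta},\qquad C=C(n,\alpha,\delta,M,R_0).$$

Let $\partial^*\Omega$ be the set of $x_0\in\partial\Omega$ such that, for every $r>0$, some $\chi\in C_c^\infty(B_r(x_0))$ satisfies $\chi|_\Omega\notin H_0^1(\Omega)$. These are the points near which a nonzero voltage can be applied.

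**Theorem 2.** Let $\gamma_1,\gamma_2$ be measurable, bounded between positive constants, and have limits $\gamma_j(x_0)$ at a point $x_0\in\partial^*\Omega$. Then
$$|\gamma_1(x_0)-\gamma_2(x_0)|\le\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|.$$
The set $\partial^*\Omega$ contains every $x_0\in\partial\Omega$ such that $|B_r(x_0)\setminus\Omega|>0$ for all $r>0$.

Constant conductivities show that the constant $1$ is optimal.

### Previous results and what is new

*Rough domains.* In [1], $\Omega$ is an $H^1$-extension domain. Under an exterior corkscrew condition, that paper proves boundary stability for Lipschitz conductivities, and uniqueness for them when $n\ge3$. Its logarithmic interior estimate concerns $W^{2,\infty}$ conductivities that are constant near $\partial\Omega$. Theorems 1 and 2 contain these three results and remove the geometric hypotheses.

*Uniqueness on Lipschitz domains, $n\ge3$.* After Sylvester–Uhlmann [2] and Haberman–Tataru [3], Caro and Rogers [4] treated Lipschitz conductivities. Two recent preprints go below Lipschitz on the Hölder scale, using the averaged trace norm method of [5].

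- Liu [6] proves uniqueness for $n=3$ and $\alpha>0.8146\ldots$
- Chen, Jiang, Liu and Tao [7, Theorem 1.3] prove it for all $n\ge3$ and $\alpha>\sqrt3-1=0.732\ldots$ They announce $\alpha>11/16$ for $n=3$ without proof.

Theorem 1 lowers the threshold to $1/2$, which is new even on a ball. The paper [7] also treats uniformly elliptic $W^{1,2}$ conductivities, a class not comparable with ours. For $n=3$, a counterexample with bounded measurable conductivities is given in the preprint [8]. We make no claim for $\alpha\le1/2$. The exponent $1/2$ is also the one at which Liu [6] proves unique continuation.

*Stability, $n\ge3$.* Logarithmic stability is due to Alessandrini [9], and a logarithmic modulus is unavoidable [10]. The best Hölder-scale result I know is that of Caro, García and Reyes [11], for $C^{1,\epsilon}$ conductivities on Lipschitz domains. See [12] for some Sobolev classes. Theorem 1 lowers the Hölder requirement by half a derivative.

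For $n=2$, rougher conductivities can be treated on regular domains [13, 14]. There only the generality of $\Omega$ is new.

### Method

We solve the conductivity equation for $\gamma_1$ in $x$ and for $\gamma_2$ in $y$ simultaneously, while approximately prescribing the diagonal values of the solution $U(x,y)$.

We use a convex weight adapted to the tube $|x-y|\lesssim h$. Inverting the system $(\Delta_x,\Delta_y)$ there costs a factor $(h+h|k|)^{-1}$, where $k$ is the frequency along the diagonal. After a Liouville transform, the perturbation has size $h^\alpha$. It oscillates, so it couples low frequencies $k$ to each other only weakly. Only the square root of the worst loss is therefore paid, and a Neumann series converges with ratio $O(h^{\alpha-1/2})$.

Several ingredients are classical:

- Faddeev's Green function [2] and its $\bar\partial$-derivative in the spectral parameter (Beals–Coifman, Nachman–Ablowitz);
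- Fourier–Laplace patching with convex weights, in the spirit of Ehrenpreis and Hörmander;
- smoothing before the Liouville transform [15];
- the equation for $\log(\gamma_1/\gamma_2)$ [2, 9];
- oscillating boundary data (Kohn–Vogelius).

**Conventions.** Functions may be complex, and pairings are bilinear. Since the range of $\delta$ is open, we may assume $\alpha<1$. Implicit constants depend only on $n,\alpha,\delta,M,R_0$ and fixed cutoffs. We fix a radial $\eta\in C_c^\infty(B_1)$ with $\eta\ge0$ and $\int\eta=1$, and put $\eta_t=t^{-n}\eta(\cdot/t)$.

We use the interior Schauder estimate [16, Chapter 8]: if $\gamma\in C^\alpha$ is uniformly positive and $\nabla\cdot\gamma\nabla u=f+\nabla\cdot F$, then the $C^{1,\alpha}$ norm of $u$ on a smaller ball is $\lesssim\|u\|_{L^2}+\|f\|_\infty+\|F\|_{C^\alpha}$. We also use that $C^\alpha$ functions multiply $H^t$ for $|t|<\alpha$, and that $C_c^{m,\alpha}\subset H^{m+t}$ for $t<\alpha$.

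## 2. The boundary, and reduction to a ball

**Proof of Theorem 2.** Write $E_\gamma(f)=\langle\Lambda_\gamma f,f\rangle$ for real $f$, and fix $r>0$. We first find real $f_m\in C_c^\infty(B_r(x_0))$ with
$$|f_m|\le1,\qquad E_1(f_m)\to\infty,\tag{2.1}$$
where $E_1$ is the energy for the conductivity $1$.

Choose $\chi_0\in C_c^\infty(B_r(x_0))$ whose restriction is not in $H^1_0(\Omega)$. Choose $\chi\in C_c^\infty(B_r(x_0))$ with $0\le\chi\le1$ and $\chi=1$ on $\operatorname{supp}\chi_0$. Then $\chi^2\notin H_0^1(\Omega)$.

Let $u_\xi$ be harmonic in $\Omega$ with data $\chi e^{i\xi\cdot x}$. By the weak maximum principle, the value at $x\in\Omega$ of the harmonic function with data $f\in C_c^\infty(\mathbb R^n)$ is $\int f\,d\omega_x$, for a positive measure $\omega_x$ of mass at most one. In particular $|u_\xi|\le1$.

The measure $\omega_x$ has no atoms. Indeed, since $n\ge2$, there are nonnegative test functions equal to $1$ at a given point and tending to $0$ in $H^1(\mathbb R^n)$. The harmonic functions with these data tend to $0$ in $H^1(\Omega)$, hence at $x$.

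By Wiener's lemma, the mean of $|u_\xi(x)|^2$ over $|\xi|\le R$ tends to $0$ as $R\to\infty$. Dominated convergence gives a sequence $\xi_m$ with $u_{\xi_m}\to0$ in $L^2(\Omega)$. Suppose a subsequence were bounded in $H^1$. Then
$$\chi^2-|u_{\xi_m}|^2=\operatorname{Re}\big[(\chi e^{i\xi_m\cdot x}-u_{\xi_m})\overline{(\chi e^{i\xi_m\cdot x}+u_{\xi_m})}\big]\in H_0^1(\Omega)$$
would converge weakly to $\chi^2$, a contradiction. Taking real or imaginary parts gives (2.1).

For $\gamma\in\{1,\gamma_1,\gamma_2\}$, let $u$ be the $\gamma$-solution with data $f_m$, so $|u|\le1$. Test its equation with $\vartheta^2u$, where $\vartheta$ is Lipschitz, vanishes on $B_r(x_0)$, and equals $1$ off $B_{2r}(x_0)$. This gives $\int_{\Omega\setminus B_{2r}(x_0)}|\nabla u|^2\le C_r$, uniformly in $m$. By the Dirichlet principle,
$$\Big(\inf_{\Omega\cap B_{2r}(x_0)}\gamma\Big)E_1(f_m)-C_r\le E_\gamma(f_m)\le\Big(\sup_{\Omega\cap B_{2r}(x_0)}\gamma\Big)E_1(f_m)+C_r .$$
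Also $|E_{\gamma_1}(f_m)-E_{\gamma_2}(f_m)|\le\|\Lambda_{\gamma_1}-\Lambda_{\gamma_2}\|\,(E_1(f_m)+|\Omega|)$. Divide by $E_1(f_m)$, let $m\to\infty$, and then let $r\to0$. This proves the estimate.

Finally, let $x_0\in\partial\Omega\setminus\partial^*\Omega$. Some cutoff $\chi$ equal to $1$ on a ball $B'$ about $x_0$ restricts to an element of $H_0^1(\Omega)$. Then $\chi1_\Omega\in H^1(\mathbb R^n)$ has zero gradient on $B'$. So $1_\Omega$ is a.e. constant on $B'$, and $|B'\setminus\Omega|=0$. ∎

**Reduction of Theorem 1.** After a translation and a dilation depending only on $R_0$, assume $\overline\Omega\subset B_{1/2}$. Extend the $\gamma_j$ continuously to $\overline\Omega$.

Let $\Omega'$ be the open set of points having a neighbourhood $B'$ with $|B'\setminus\Omega|=0$. Then $\Omega\subset\Omega'\subset\overline\Omega$ and $|\Omega'\setminus\Omega|=0$. By Theorem 2, $|\gamma_1-\gamma_2|\le\varepsilon$ on $\partial\Omega'$. Hence
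$$d=1_{\Omega'}\operatorname{sgn}(\gamma_2-\gamma_1)\,(|\gamma_2-\gamma_1|-\varepsilon)_+$$
has $C^\alpha(\mathbb R^n)$ norm $\lesssim1$, because a segment leaving $\Omega'$ meets $\partial\Omega'$.

By McShane extension, truncation and a cutoff, extend $\gamma_1$ to $\tilde\gamma_1:\mathbb R^n\to[M^{-1},M]$, with $C^\alpha$ norm $\lesssim1$ and equal to $1$ off $B_{3/4}$. Put $\tilde\gamma_2=\tilde\gamma_1+d$. It has the same properties, $|\tilde\gamma_2-\gamma_2|\le\varepsilon$ on $\Omega$, and $\tilde\gamma_1=\tilde\gamma_2$ a.e. off $\Omega$.

For solutions $u,v$ with conductivities $\gamma,\gamma'$, the definition and the symmetry of $\Lambda$ give
$$\langle(\Lambda_\gamma-\Lambda_{\gamma'})u,v\rangle=\int_\Omega(\gamma-\gamma')\nabla u\cdot\nabla v.$$
This shows that $\|\Lambda_{\tilde\gamma_2}-\Lambda_{\gamma_2}\|\lesssim\varepsilon$, so $\|\Lambda_{\tilde\gamma_1}-\Lambda_{\tilde\gamma_2}\|\lesssim\varepsilon$. Apply the identity again to solutions on $B:=B_3$, restricted to $\Omega$, and drop the tildes. We arrive at the following setting.

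> We have $\gamma_j=e^{2\varphi_j}$, with $\varphi_j$ real, supported in $B_1$, and $\|\varphi_j\|_{C^\alpha}\lesssim1$. For every $\gamma_1$-solution $u$ and $\gamma_2$-solution $v$ in $H^1(B)$,
> $$\mathfrak B(u,v):=\int_B(\gamma_1-\gamma_2)\nabla u\cdot\nabla v\quad\text{satisfies}\quad|\mathfrak B(u,v)|\lesssim\varepsilon\|u\|_{H^1(B)}\|v\|_{H^1(B)}.\tag{2.2}$$

It remains to bound $\|\varphi_1-\varphi_2\|_\infty$.

## 3. The doubled Laplace system

### 3.1. Coordinates, weight and norms

Let $0<h\le h_0$, with $h_0$ small. All constants are independent of $h$. On $\mathbb R^{2n}$ use coordinates $w=(z,X)$, where
$$x=X+hz,\qquad y=X-hz.$$
Thus $\nabla_X=\nabla_x+\nabla_y$. Unless stated otherwise, Fourier transforms and $L^2$ norms on $\mathbb R^{2n}$ refer to $w$.

For $Z=(Z',K)\in\mathbb C^{2n}$ we have $Z\cdot w=\zeta_1\cdot x+\zeta_2\cdot y$, where
$$\zeta_1=\tfrac12(K+Z'/h),\qquad\zeta_2=\tfrac12(K-Z'/h).$$
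Put $q_j=\zeta_j\cdot\zeta_j$. For a real frequency $\omega=(\omega',k)$, define $\xi_1,\xi_2$ by the same formulas.

Set
$$p=\frac{2\alpha}{2\alpha-1}>2,\qquad\Psi(w)=\frac{\langle w\rangle^p}{p},\qquad\langle w\rangle=(1+|w|^2)^{1/2}.$$
Then $\nabla\Psi=\langle w\rangle^{p-2}w$ and $\nabla^2\Psi\ge\langle w\rangle^{p-2}I$.

The function $\langle w\rangle^{1-p/2}\le1$ varies by a bounded factor on unit balls. So there is a cover of $\mathbb R^{2n}$, independent of $h$, by balls
$$D_a=B(w_a,\ell_a),\qquad\ell_a=r_a^{1-p/2},\qquad r_a=\langle w_a\rangle,$$
whose halves still cover and whose fixed dilates have bounded overlap. Take a partition of unity $\chi_a\in C_c^\infty(D_a)$ with $|\partial^\beta\chi_a|\lesssim_\beta\ell_a^{-|\beta|}$. Write $a\sim b$ if $D_a\cap D_b\ne\emptyset$. Since $n\ge2$, we can move the centres $w_a=(z_a,X_a)$ slightly so that the $z_a$ are pairwise linearly independent.

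Put
$$N_a=r_a^{p-1},\qquad T_a=N_a/h,\qquad\nu_a=N_a\ell_a\ge1,\qquad\lambda_a=\nabla\Psi(w_a).$$
The choice of $p$ gives $\nu_a=N_a^\alpha$, that is,
$$T_a^{-\alpha}h^{-1/2}=h^{\alpha-1/2}\nu_a^{-1}.\tag{3.1}$$

For $\mathbf s=(i,j,l)\in\{-1,0,1\}^3$, define
$$g_a(k)=h^{1/2}+\min(|k|/T_a,1),\qquad m_a^{\mathbf s}(\omega)=(T_a+|\xi_1|)^i(T_a+|\xi_2|)^jg_a(k)^l,$$
and $\|u\|_{a;\mathbf s}=\|m_a^{\mathbf s}\hat u\|_{L^2}$. Since $1/N_a\le\ell_a$,
$$m_a^{\mathbf s}(\omega+\tilde\omega)\lesssim\langle\ell_a\tilde\omega\rangle^3m_a^{\mathbf s}(\omega).\tag{3.2}$$
Young's inequality gives the following rule.

**(M)** If $\psi$ is supported in a ball of radius $R\ell_a$, $R\ge1$, and $|\partial^\beta\psi|\le A\ell_a^{-|\beta|}$ for $|\beta|\le2n+4$, then $\|\psi u\|_{a;\mathbf s}\lesssim AR^{2n}\|u\|_{a;\mathbf s}$.

Let $\Psi_a(w)=\Psi(w_a)+\lambda_a\cdot(w-w_a)$. On fixed dilates of $D_a$ we have $|\partial^\beta(\Psi-\Psi_a)|\lesssim\ell_a^{-|\beta|}$. By (M), the weights $e^{-\Psi}$ and $e^{-\Psi_a}$ are interchangeable there. Conjugation by $e^{\Psi_a}$ adds constant vectors of size $O(T_a)$ to $\nabla_x$ and $\nabla_y$. The norms attached to neighbouring balls are uniformly equivalent.

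Let $\Sigma=\{|x|\le2\}\cup\{|y|\le2\}$. We use five Banach spaces of distributions, each with a norm
$$\sup_a\nu_a^t\,\|\chi_ae^{-\Psi}u\|_{a;\mathbf s}.$$

| Space | $\mathbf s$ | $t$ | Support |
|---|---|---|---|
| $\mathcal V$ | $(1,1,1)$ | $0$ | arbitrary |
| $\mathcal V'$ | $(1,-1,1)$ | $0$ | arbitrary |
| $\mathcal F_1$ | $(-1,1,-1)$ | $1$ | in $\Sigma$ |
| $\mathcal F_2$ | $(1,-1,-1)$ | $1$ | in $\Sigma$ |
| $\mathcal J$ | $(-1,-1,-1)$ | $1$ | in $\Sigma$ |

**Proposition 3.** There are linear operators $S:\mathcal F_1\times\mathcal F_2\to\mathcal V$ and $G:\mathcal J\to\mathcal V'$, bounded uniformly in $h$, such that $\Delta_xG=I$ and
$$\Delta_xSF=F_1,\qquad\Delta_ySF=F_2+G(\Delta_yF_1-\Delta_xF_2).$$

Note that $\Delta_yF_1-\Delta_xF_2\in\mathcal J$. The rest of this section proves the proposition.

### 3.2. Local operators

Call $a$ *active* if $D_a$ meets $\{|X|\le2+|z|\}$. This set contains $\Sigma$ and does not depend on $h$. For active $a\sim b$, possibly equal, let $\mathcal K_{ab}$ be the convex hull of the closed balls $\overline B(\lambda_a,c_0/\ell_a)$ and $\overline B(\lambda_b,c_0/\ell_b)$. Its diameter is $\lesssim1/\ell_a=N_a/\nu_a$.

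If $c_0$ is small, every $\lambda=(\lambda',\lambda'')\in\mathcal K_{ab}$ satisfies $|\lambda'|\gtrsim N_a$. For large $r_a$ this holds because $|z_a|\gtrsim r_a$ and $\nu_a$ is large. For the finitely many other pairs, the choice of the $z_a$ ensures that $[\lambda_a,\lambda_b]$ avoids $\{\lambda'=0\}$. Consequently, for small $h_0$,
$$|\operatorname{Re}\zeta_1|\asymp|\operatorname{Re}\zeta_2|\asymp T_a,\qquad|\operatorname{Re}K|\lesssim hT_a\qquad\text{when }\operatorname{Re}Z\in\mathcal K_{ab}.\tag{3.3}$$

Fix a smooth probability density $\theta$ supported in the unit ball of $\mathbb R^{2n}$. Let $\theta_a$ be its rescaling to a probability density on $B(\lambda_a,c_0/\ell_a)$. Then
$$\theta_a-\theta_b=\nabla\cdot\Theta_{ab},\qquad\operatorname{supp}\Theta_{ab}\subset\mathcal K_{ab},\qquad|\Theta_{ab}|\lesssim\ell_a^{2n-1}.$$
To see this, interpolate the centre $\lambda_t$ and the radius $\rho_t$ linearly. The corresponding densities satisfy $\partial_t\theta_t=-\nabla\cdot[\theta_t(\dot\lambda_t+\dot\rho_t(\lambda-\lambda_t)/\rho_t)]$, which we integrate in $t$.

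Let $\mu$ be a measure on $\mathbb C^{2n}$ of polynomial growth, with $\operatorname{Re}Z$ bounded on its support. For a compactly supported distribution $f$, define the distribution
$$I_\mu f=(2\pi)^{-2n}\int e^{Z\cdot w}\tilde f(Z)\,d\mu(Z),\qquad\tilde f(Z)=\langle f,e^{-Z\cdot w}\rangle .$$
When it is paired with a test function $\psi$, the integrand $\tilde f(Z)\tilde\psi(-Z)$ is entire and decreases rapidly in $\operatorname{Im}Z$. We have $\Delta_xI_\mu=I_\mu\Delta_x=I_{q_1\mu}$, and likewise for $y$ and $q_2$. By Fourier inversion, $I_\mu$ is the identity for $\mu=\theta_a(\operatorname{Re}Z)\,dZ$, where $dZ$ is Lebesgue measure.

Define $G_a=I_{\mu_a}$ and $H_{ab}=I_{\mu_{ab}}$ by
$$\mu_a=\frac{\theta_a(\operatorname{Re}Z)}{q_1}\,dZ,\qquad\mu_{ab}=-2\pi\,\Theta_{ab}(\operatorname{Re}Z)\cdot\overline{\nabla_Zq_1}\;\frac{\delta_0(q_1)}{q_2}\,dZ.$$
Here $\delta_0(q_1)$ is the pullback of the Dirac mass at $0\in\mathbb C$. It is defined because $\nabla_Zq_1\ne0$ by (3.3). Lemma 4 below shows that both measures are locally finite and of polynomial growth.

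We have
$$\Delta_xG_a=G_a\Delta_x=I,\qquad\Delta_xH_{ab}=0,\qquad\Delta_yH_{ab}=G_a-G_b.\tag{3.4}$$
Only the last identity needs comment. Write $(\theta_a-\theta_b)(\operatorname{Re}Z)=2\sum_j\partial_{\bar Z_j}[\Theta_{ab,j}(\operatorname{Re}Z)]$. Integrate by parts against the entire integrand, using $\partial_{\bar Z_j}(1/q_1)=\pi\,\overline{\partial_{Z_j}q_1}\,\delta_0(q_1)$. This gives $G_a-G_b=I_{q_2\mu_{ab}}$.

**Lemma 4.** Let $\mathcal C_a(\omega)=\{Z:|\operatorname{Im}Z-\omega|\le1/\ell_a\}$. Omitting the index $a$ on the parameters,
$$|\mu_a|(\mathcal C_a(\omega))\lesssim\frac{\ell^{-2n}\,\nu}{(T+|\xi_1|)^2},\qquad|\mu_{ab}|(\mathcal C_a(\omega))\lesssim\frac{\ell^{-2n}\,\nu^2}{(T+|\xi_1|)^2(T+|\xi_2|)^2g(k)^2}.$$

*Proof.* Put $\sigma=1/(h\ell)=T/\nu$ and $\mathcal O=\mathcal C_a(\omega)\cap\{\operatorname{Re}Z\in\mathcal K_{ab}\}$. In the coordinates $(\zeta_1,K)$, the set $\mathcal O$ lies in a product of balls of radii $C\sigma$ and $Ch\sigma$. Define
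$$\operatorname{Av}F=\sigma^{-2n}(h\sigma)^{-2n}\int_{\mathcal O}F\,d\zeta_1\,dK=C_n\ell^{4n}\int_{\mathcal O}F\,dZ.$$
On $q_1=0$ we have $|\operatorname{Im}\zeta_1|=|\operatorname{Re}\zeta_1|\asymp T$, so $|\nabla_Zq_1|\lesssim T/h$. The two masses are therefore bounded by constant multiples of
$$\ell^{-2n}\operatorname{Av}|q_1|^{-1}\qquad\text{and}\qquad\ell^{-2n}\sigma T\operatorname{Av}\big(\delta_0(q_1)/|q_2|\big).\tag{3.5}$$

On the part of a ball of radius $\rho$ in $\mathbb C^n$ where $|\zeta|\gtrsim T$,
$$\int|\zeta\cdot\zeta|^{-1}d\zeta\lesssim\rho^{2n-1}T^{-1},\qquad\int\delta_0(\zeta\cdot\zeta)\,d\zeta\lesssim\rho^{2n-2}T^{-2}.\tag{3.6}$$
To check this, split according to the largest coordinate $t$ and freeze the others. Then $\zeta\cdot\zeta=(t-t_0)(t+t_0)$, and one factor has modulus $\gtrsim T$. Integrating in $t$ gives both bounds.

Thus $\operatorname{Av}|q_1|^{-1}\lesssim(\sigma T)^{-1}=\nu T^{-2}$. Also $|q_j|\gtrsim|\xi_j|^2$ on $\mathcal O$ if $|\xi_j|\ge CT$ with $C$ large. This proves the first estimate.

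The second mass vanishes unless $|\xi_1|\lesssim T$. By (3.6), $\operatorname{Av}\delta_0(q_1)\lesssim(\sigma T)^{-2}$. Since $g\le2$ and $\nu\ge1$, this settles the case $|\xi_2|\ge CT$. In the remaining case, because $g(k)^2\lesssim h+|k|/T$, it suffices by (3.5) to prove
$$\operatorname{Av}\big(\delta_0(q_1)/|q_2|\big)\lesssim\sigma^{-3}T^{-2}(hT+|k|)^{-1}.\tag{3.7}$$

Integrate first in $K$, applying (3.6) to $\zeta_2=K-\zeta_1$ with $\rho=Ch\sigma$. This gives the bound $(\sigma T)^{-2}(h\sigma T)^{-1}$, which is (3.7) for $|k|\lesssim hT$.

Now let $|k|\ge ChT$ with $C$ large. On $\mathcal O$ we have $|K-ik|\lesssim hT$. If $q_1=0$, the real and imaginary parts of $\zeta_1$ are orthogonal and of equal length. Since $k$ is real, $|k\cdot\zeta_1|^2\le\frac12|k|^2|\zeta_1|^2$. Hence $|k\wedge\zeta_1|^2\ge\frac12|k|^2|\zeta_1|^2$, and
$$|K\wedge\zeta_1|\gtrsim|k|T.$$

Fix $K$. On $q_1=0$, the function $q_2$ equals the affine function $P=K\cdot K-2K\cdot\zeta_1$. Its values lie in a disc of radius $O(\sigma|k|)$. At each point under consideration, the complex Jacobian of $(q_1,P)$ with respect to some two coordinates of $\zeta_1$ has modulus $\gtrsim|k|T$.

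Split according to that pair and freeze the other coordinates. The resulting map $\mathbb C^2\to\mathbb C^2$ has one quadratic and one affine component, so it is at most two-to-one where its Jacobian is nonzero. Changing variables, and using that $1/|P|$ has integral $O(\rho)$ over any disc of radius $\rho$, we get
$$\int\frac{\delta_0(q_1)}{|P|}\,d\zeta_1\lesssim\sigma^{2n-4}\,(|k|T)^{-2}\,\sigma|k|.$$
This gives (3.7). ∎

### 3.3. Summation

Put $d_{ac}=|w_a-w_c|/\min(\ell_a,\ell_c)$. Both $r_a/r_c$ and $r_c/r_a$ are at most $1+d_{ac}$. Hence the parameters and the weights $m^{\mathbf s}$ attached to $a$ and $c$ are comparable up to a fixed power of $1+d_{ac}$. By bounded overlap, at most $C(1+d)^C$ indices $a$ have $d_{ac}\le d$. So, for each $c_1>0$,
$$\sup_c\sum_ae^{-c_1d_{ac}^2}<\infty.\tag{3.8}$$

**Lemma 5.** Suppose that $|\operatorname{Re}Z-\lambda_a|\lesssim1/\ell_a$ on $\operatorname{supp}\mu$, and that
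$$|\mu|(\mathcal C_a(\omega))\le A\ell_a^{-2n}m_a^{\mathbf s}(\omega)/m_a^{\mathbf s'}(\omega)\quad\text{for all }\omega.$$
Then, for $f$ supported in $D_a$ and every index $c$,
$$\|\chi_ce^{-\Psi}I_\mu f\|_{c;\mathbf s'}\lesssim Ae^{-c_1d_{ac}^2}\|e^{-\Psi}f\|_{a;\mathbf s},$$
with a fixed $c_1>0$.

*Proof.* Write $\ell=\ell_a$ and set
$$f_0=e^{-\Psi_a}f,\qquad e_Z=e^{(Z-\lambda_a)\cdot(w-w_a)},\qquad\Gamma=e^{-c_2|w-w_a|^2/\ell^2}.$$
Let $\psi$ be a cutoff at scale $\ell$, supported in $2D_a$ and equal to $1$ on $D_a$. Then
$$\Gamma e^{-\Psi_a}I_\mu f=(2\pi)^{-2n}\int\Gamma e_Z\,\langle f_0,\psi e_Z^{-1}\rangle\,d\mu(Z).$$
For every $L$, both $\widehat{\Gamma e_Z}(\omega)$ and $\widehat{\psi e_Z^{-1}}(-\omega)$ are $O(\ell^{2n}\langle\ell(\omega-\operatorname{Im}Z)\rangle^{-L})$. Sum over cells $\mathcal C_a$ and use (3.2). The Fourier kernel of the map $f_0\mapsto\Gamma e^{-\Psi_a}I_\mu f$ is then bounded by
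$$CA\,\ell^{2n}\langle\ell(\omega-\tilde\omega)\rangle^{-2n-1}\,m_a^{\mathbf s}(\tilde\omega)/m_a^{\mathbf s'}(\omega).$$
Young's inequality gives
$$\|\Gamma e^{-\Psi_a}I_\mu f\|_{a;\mathbf s'}\lesssim A\|e^{-\Psi}f\|_{a;\mathbf s}.\tag{3.9}$$

Taylor's formula and the lower bound for $\nabla^2\Psi$ give
$$\Psi(w)-\Psi_a(w)\gtrsim|w-w_a|^2\max(r_a,\langle w\rangle)^{p-2}.$$
For small $c_2$, the same bound holds for $\Psi-\Psi_a+\log\Gamma$. On $D_c$ this function is therefore at least $c_3d_{ac}^2-C$. Its derivatives of order $|\beta|\ge1$ there are $O((1+d_{ac})^{C_\beta}\ell^{-|\beta|})$.

By (M), multiplication by $\chi_ce^{\Psi_a-\Psi}/\Gamma$ has norm $\lesssim(1+d_{ac})^Ce^{-c_3d_{ac}^2}$ for $\|\cdot\|_{a;\mathbf s'}$. Apply this to (3.9). Passing to $\|\cdot\|_{c;\mathbf s'}$ costs another power of $1+d_{ac}$. ∎

**Proof of Proposition 3.** With sums over active indices, set
$$Gf=\sum_aG_a(\chi_af),\qquad C_a=[\Delta_y,\chi_a]F_1-[\Delta_x,\chi_a]F_2,$$
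$$SF=GF_1-\sum_{a\sim b}H_{ab}(\chi_bC_a).$$

Since $g_a\le2$, Lemmas 4 and 5 apply to $G_a$ with $A\lesssim\nu_a$, $\mathbf s=(-1,j,-1)$ and $\mathbf s'=(1,j,1)$. By (3.8), $G$ is bounded from $\mathcal F_1$ to $\mathcal V$ and from $\mathcal J$ to $\mathcal V'$.

Each $x$- or $y$-derivative of $\chi_a$ costs $1/(h\ell_a)=T_a/\nu_a$. Write $[\Delta_y,\chi_a]F_1=2\nabla_y\cdot(F_1\nabla_y\chi_a)-F_1\Delta_y\chi_a$, and similarly for $F_2$. Then (M) gives
$$\|e^{-\Psi}\chi_bC_a\|_{a;(-1,-1,-1)}\lesssim\nu_a^{-2}\|F\|_{\mathcal F_1\times\mathcal F_2}.$$
Lemmas 4 and 5 apply to $H_{ab}$ with $A\lesssim\nu_a^2$, $\mathbf s=(-1,-1,-1)$ and $\mathbf s'=(1,1,1)$. So $S$ is bounded.

These estimates also show that the series below converge absolutely in local Sobolev norms. By (3.4), $\Delta_xG=I$ and $\Delta_xSF=F_1$. Put $J=\Delta_yF_1-\Delta_xF_2$. Since $\Delta_y(\chi_aF_1)=\Delta_x(\chi_aF_2)+\chi_aJ+C_a$,
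$$\Delta_yGF_1=F_2+GJ+\sum_aG_aC_a.$$
Finally $\sum_aC_a=0$, so
$$\sum_aG_aC_a=\sum_{a\sim b}(G_a-G_b)(\chi_bC_a)=\Delta_y\sum_{a\sim b}H_{ab}(\chi_bC_a).\qquad∎$$

## 4. The doubled conductivity system

Let $L_1=\nabla_x\cdot\gamma_1(x)\nabla_x$ and $L_2=\nabla_y\cdot\gamma_2(y)\nabla_y$. Write $H^{i,j}=H^i_x\otimes H^j_y$ for the Hilbert tensor product. Then $L_1$ maps $H^{1,j}_{\rm loc}$ to $H^{-1,j}_{\rm loc}$, and similarly for $L_2$. On $H^{1,1}_{\rm loc}$ we have $L_1L_2=L_2L_1$.

Put $\varphi_{j,a}=\eta_{1/T_a}*\varphi_j$, and define the smooth bounded functions
$$\Phi_1=\sum_a\chi_a(w)\varphi_{1,a}(x),\qquad\Phi_2=\sum_a\chi_a(w)\varphi_{2,a}(y),$$
where the sums are over all indices. Define $R_1,R_2,R_1'$ by
$$\begin{aligned}\Delta_x+R_1&=e^{\Phi_2-\Phi_1}L_1e^{-\Phi_1-\Phi_2},\\ \Delta_y+R_2&=e^{\Phi_1-\Phi_2}L_2e^{-\Phi_1-\Phi_2},\\ \Delta_x+R_1'&=e^{-\Phi_1-\Phi_2}L_1e^{\Phi_2-\Phi_1}.\end{aligned}$$
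Their coefficients are supported in $\Sigma$.

**Lemma 6.** The operators $R_j:\mathcal V\to\mathcal F_j$ and $R_1':\mathcal V'\to\mathcal J$ have norm $\lesssim h^{\alpha-1/2}$.

*Proof.* By symmetry it suffices to treat $R_1$ and $R_1'$. Fix $a$ and work on $2D_a$. Write $T=T_a$ and $\varrho=T^{-\alpha}\le h^{1/2}$. Call a function $A$ *small* if, with bounds in $L^\infty$,
$$A=O(\varrho)\quad\text{and}\quad A=T^{-1}\nabla_X\cdot A'+A'',\qquad A'=O(\varrho),\quad A''=O(\varrho h^{1/2}).$$
Any function that is $O(\varrho^2)$ is small. Since $1/(T\ell_a)\le h$, smallness is preserved under multiplication by a function $\psi=O(1)$ with $\nabla_X\psi=O(1/\ell_a)$.

*Step 1: the coefficients are small.* We have
$$\varphi_j-\eta_t*\varphi_j=\nabla\cdot\int_0^t\big(s^{-1}x\,\eta_s\big)*\varphi_j\,ds.$$
The kernel $s^{-1}x\eta_s$ has mean zero, so the integral is $O(t^{1+\alpha})$. Also $(T^{-1}\partial)^\beta\varphi_{j,b}=O(\varrho)$ for $|\beta|\ge1$ and $T_b\asymp T$. On functions of $x$ alone or of $y$ alone, $\nabla_X$ is the ordinary gradient. It follows that these functions, evaluated at $x$ or at $y$, are small:
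$$\varphi_j-\varphi_{j,a},\qquad T^{-2}\Delta\varphi_{j,a},\qquad(T^{-1}\partial)^\beta(\varphi_{j,b}-\varphi_{j,a})\quad(|\beta|\ge0).$$

Write $\Phi_j=\varphi_{j,a}+\Upsilon_j$, where $\Upsilon_j=\sum_b\chi_b(\varphi_{j,b}-\varphi_{j,a})$. Then every $(T^{-1}\partial_{x,y})^\beta\Upsilon_j$ is small.

Put $E=e^{2(\varphi_1-\Phi_1)}-1$ and $b_j=\nabla_x\Phi_j$. Note that $b_2=\nabla_x\Upsilon_2$. We have
$$\Delta_x+R_1=(\nabla_x+b_1-b_2)\cdot(1+E)(\nabla_x-b_1-b_2).$$
The first-order terms linear in $b_1$ cancel, leaving
$$R_1V=\nabla_x\cdot(E\nabla_xV)-(\Delta_x\Phi_1)V-\nabla_x\cdot(b_2V)-b_2\cdot\nabla_xV+\cdots.$$
Each omitted term contains at least two factors from $E,b_1,b_2$.

The functions
$$E=2(\varphi_1-\varphi_{1,a}-\Upsilon_1)+O(\varrho^2),\qquad T^{-2}\Delta_x\Phi_1,\qquad T^{-1}b_2$$
are small. So are their $T^{-1}\nabla_y$-derivatives, because $\nabla_y$ falls only on the $\Upsilon_j$. Moreover $E$, $T^{-1}b_1$, $T^{-1}b_2$ and their $T^{-1}\nabla_y$-derivatives are all $O(\varrho)$. Products of two or more of them are thus $O(\varrho^2)$.

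Hence $R_1$ is a finite sum of terms
$$T^2(T^{-1}\partial_x)^\beta A\,(T^{-1}\partial_x)^{\beta'},\qquad|\beta|,|\beta'|\le1,\tag{4.1}$$
with $A$ and $T^{-1}\nabla_yA$ small. The same holds for $R_1'$, where only the sign of $b_2$ changes. To estimate these operators on $D_a$, we may cut $A$ off inside $2D_a$.

*Step 2: multiplication by a small function.* Write $\|u\|_g=\|u\|_{a;(0,0,1)}$. Split $u=u_{\rm lo}+u_{\rm hi}$ at $|k|=T$. Then
$$h^{1/2}\|u\|_2+\|u_{\rm hi}\|_2+T^{-1}\|\nabla_Xu_{\rm lo}\|_2\lesssim\|u\|_g.$$
In $\int Auv$, use $A=O(\varrho)$ for the terms with a high-frequency factor. In $\int Au_{\rm lo}v_{\rm lo}$, use the decomposition of $A$ and integrate by parts. This gives
$$\Big|\int Auv\Big|\lesssim\varrho h^{-1/2}\|u\|_g\|v\|_g.$$
So multiplication by $A$ maps the index $(0,j,1)$ to $(0,j,-1)$ with norm $\lesssim\varrho h^{-1/2}$ when $j=0$. The case $j=1$ follows from the Leibniz rule in $y$, and the case $j=-1$ follows from that by duality.

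After conjugation by $e^{\Psi_a}$, the operator (4.1) therefore maps $(1,j,1)$ to $(-1,j,-1)$ with norm $\lesssim\varrho h^{-1/2}$. By (3.1), this equals $h^{\alpha-1/2}\nu_a^{-1}$. Localize using (M) and take the supremum over $a$. ∎

**Proposition 7.** Let $h\le h_0$, and let $V_0\in\mathcal V$ satisfy $\Delta_xV_0=\Delta_yV_0=0$. There is $V\in\mathcal V$ with
$$\|V-V_0\|_{\mathcal V}\lesssim h^{\alpha-1/2}\|V_0\|_{\mathcal V}$$
such that $U=e^{-\Phi_1-\Phi_2}V$ satisfies $L_1U=L_2U=0$ on $\mathbb R^{2n}$.

*Proof.* Let $R=(R_1,R_2)$. For small $h_0$, both $RS$ and $R_1'G$ have norm at most $1/2$. Solve $(I+RS)F=-RV_0$ and put $V=V_0+SF$. The norm estimate follows, and $RV=-F$.

With $J=\Delta_yF_1-\Delta_xF_2\in\mathcal J$, Proposition 3 gives
$$(\Delta_x+R_1)V=0,\qquad(\Delta_y+R_2)V=GJ.$$
The first equation says that $L_1U=0$. Hence
$$(I+R_1'G)J=(\Delta_x+R_1')GJ=e^{-\Phi_1-\Phi_2}L_1L_2U=e^{-\Phi_1-\Phi_2}L_2L_1U=0.$$
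Thus $J=0$, and so $L_2U=0$. ∎

## 5. Products of solutions

Fix $\chi\in C_c^\infty(B_2)$ equal to $1$ near $\overline{B_1}$. For functions on $\mathbb R^n$, put
$$\|f\|_h=\|\varpi_h\hat f\|_2,\qquad\varpi_h(k)=h^{1/2}+h|k|+(h|k|)^{3/2}.$$

**Proposition 8.** Let $h\le h_0$, and let $f\in L^2(\mathbb R^n)$ have Fourier support in $\{|k|\le1/h\}$. There are $\gamma_1$-solutions $u_m$ and $\gamma_2$-solutions $v_m$ in $B$ such that
$$\sum_m\|u_m\|_{H^1(B)}\|v_m\|_{H^1(B)}\le e^{Ch^{-p}}\|f\|_h,\qquad\Big\|\chi\Big(\sum_mu_mv_m-f\Big)\Big\|_h\lesssim h^{\alpha-1/2}\|f\|_h.$$

By the Schauder estimate, the series $\sum u_mv_m$ converges in $C^{1,\alpha}(B_2)$.

*Proof.* Normalize $\|f\|_h=1$. We also use the stronger norm
$$[u]_h=h^{1/2}\|u\|_2+\|h\nabla u\|_2+\|h^2\nabla^2u\|_2\gtrsim\|u\|_h.$$

*Step 1: construction.* Let $\kappa=e^{\varphi_1+\varphi_2}$. Let $\kappa_h$ be its mollification at scale $h$ by a real Schwartz kernel of integral one with Fourier support in the unit ball. Then
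$$\kappa_h-\kappa=O(h^\alpha),\qquad(h\partial)^\beta\kappa_h=O(h^\alpha)\quad(|\beta|\ge1).$$
So $\kappa_h$ and $\chi/\kappa_h$ are uniformly bounded multipliers for $[\cdot]_h$. The function $f_1=\kappa_hf$ has Fourier support in $|k|\le2/h$, and $[f_1]_h\lesssim1$.

Choose measurably a unit vector $\mathbf n(k)\perp k$, and set
$$V_0(z,X)=(2\pi)^{-n}\int e^{ik\cdot X+h|k|\mathbf n(k)\cdot z}\hat f_1(k)\,dk.$$
Each exponential has $\zeta_{1,2}=\frac12(ik\pm|k|\mathbf n(k))$, so $q_1=q_2=0$. Thus $V_0$ is harmonic in $x$ and in $y$, and it equals $f_1$ on the diagonal.

We have $m_a^{(1,1,1)}\lesssim T_a^2(1+|\omega'|+h|k|)^2(h^{1/2}+h|k|)$. Plancherel's theorem in $X$ gives
$$\|V_0\|_{\mathcal V}\lesssim h^{-2}\sup_ar_a^C\exp\Big(2r_a-\inf_{D_a}\Psi\Big)\lesssim h^{-2}.$$
Let $V$ and $U$ be given by Proposition 7.

Let $\mathcal W=\{|z|\le5,\ |X|\le3\}$. Put $W=\psi(V-V_0)$, where $\psi$ is a fixed cutoff equal to $1$ on $\mathcal W$. A fixed finite set of balls $D_a$ meets $\operatorname{supp}\psi$, and these have $T_a\asymp1/h$. Therefore
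$$\big\|(h^{1/2}+\min(h|k|,1))\hat W\big\|_2\lesssim h^{\alpha-1/2},\qquad\|U\|_{L^2(\mathcal W)}+\|V\|_{L^2(\mathcal W)}\lesssim h^{-1/2}.\tag{5.1}$$

*Step 2: expansion into products.* Regard $U$ as a function of $(x,y)$. On $B_4\times B_4$ we have $|w|\lesssim1/h$, so the $H^{1,1}$ norm of $U$ there is at most $e^{Ch^{-p}}$.

Take $\vartheta\in C_c^\infty(\{2<|x|<4\})$ equal to $1$ near $\partial B$. The function $U$ is harmonic where $|x|,|y|>1$. Hence each $C^N$ norm of $\vartheta(x)\vartheta(y)U$ is at most $C_Ne^{Ch^{-p}}$. Expand this function in a Fourier series $\sum c_{ij}e_i(x)e_j(y)$ on $[-4,4]^{2n}$. Then
$$\sum|c_{ij}|\,\|e_i\|_{H^1(B)}\|e_j\|_{H^1(B)}\le e^{Ch^{-p}}.$$

Let $\Pi_j$ be the bounded projection of $H^1(B)$ onto the $\gamma_j$-solutions along $H_0^1(B)$. Then $\Pi_j(\vartheta u)=\Pi_ju$. The equations $L_1U=L_2U=0$ give $U=(\Pi_1\otimes\Pi_2)U$ on $B\times B$. So
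$$U=\sum c_{ij}\,\Pi_1e_i\otimes\Pi_2e_j=:\sum_mu_m\otimes v_m .$$
This proves the first estimate. Write $U^\Delta(X)=\sum u_m(X)v_m(X)$.

*Step 3: the averaged diagonal.* Define
$$\mathcal MU(X)=\iint\eta_h(x-X)\eta_h(y-X)U(x,y)\,dx\,dy.$$
The mean value property gives $\mathcal MV_0=\kappa_hf$. So, on $B_2$,
$$\kappa_h(\mathcal MU-f)=\mathcal MW+(\kappa_h\mathcal MU-\mathcal MV).$$

In terms of the partial Fourier transform in $X$, we have $\widehat{\mathcal MW}(k)=\int\Xi(z,hk)\hat W(z,k)\,dz$ for a fixed Schwartz function $\Xi$. By (5.1), $[\mathcal MW]_h\lesssim h^{\alpha-1/2}$.

The second term is obtained by integrating $V$ against the kernel
$$\big(\kappa_h(X)e^{-(\Phi_1+\Phi_2)(x,y)}-1\big)\,\eta_h(x-X)\eta_h(y-X).$$
This kernel and its $(h\partial_X)^\beta$-derivatives are $O(h^{\alpha-2n})$, and they are supported in $|x-X|,|y-X|\le h$. Use Cauchy–Schwarz and $dx\,dy=(2h)^n\,dw$. For $|\beta|\le2$, the $(h\partial)^\beta$-derivative of the second term has $L^2(B_2)$ norm $\lesssim h^\alpha\|V\|_{L^2(\mathcal W)}\lesssim h^{\alpha-1/2}$. Multiplying by $\chi/\kappa_h$, we obtain
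$$\|\chi(\mathcal MU-f)\|_h\lesssim h^{\alpha-1/2}.\tag{5.2}$$

*Step 4: removing the average.* Fix $X_0\in B_{5/2}$ and rescale $B_{5h}(X_0)$ to $B_5$. After division by constants, the conductivities become $1+O(h^\alpha)$ in $C^\alpha(B_5)$. Let $\mathcal H_j\subset L^2(B_5)$ be the closed subspace of solutions for the $j$-th rescaled conductivity, which we call $\gamma$.

For $u\in\mathcal H_j$ we have $\|u\|_{C^{1,\alpha}(B_4)}\lesssim\|u\|_2$. Solve $\Delta u'=\nabla\cdot((1-\gamma)\nabla u)$ in $H^1_0(B_4)$. Then $u-u'$ is harmonic and $\|u'\|_{C^{1,\alpha}(B_3)}\lesssim h^\alpha\|u\|_2$. By the mean value property,
$$\|u-\eta*u\|_{C^{1,\alpha}(B_1)}\lesssim h^\alpha\|u\|_2.$$

Thus the functionals $l_j(X):u\mapsto u(X)$ and $l_j'(X):u\mapsto\eta*u(X)$ define $C^{1,\alpha}$ maps $B_1\to\mathcal H_j^*$. These maps have norm $O(1)$, and their difference has norm $O(h^\alpha)$.

By Step 2, the rescaled $U$ lies in the Hilbert tensor product $\mathcal H_1\otimes\mathcal H_2$. Applying $l_1\otimes l_2-l_1'\otimes l_2'$ to it gives, in the rescaled variables,
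$$\|U^\Delta-\mathcal MU\|_{C^{1,\alpha}(B_1)}\lesssim h^\alpha\|U\|_{L^2(B_5\times B_5)}.$$

Since $\alpha>1/2$, we have $C_c^{1,\alpha}\subset H^{3/2}$. Scale back and sum the squares of these bounds over a partition of unity at scale $h$ with bounded overlap. This yields
$$\|\chi(U^\Delta-\mathcal MU)\|_h\lesssim\big\|(1-h^2\Delta)^{3/4}\big(\chi(U^\Delta-\mathcal MU)\big)\big\|_2\lesssim h^\alpha\|U\|_{L^2(\mathcal W)}\lesssim h^{\alpha-1/2}.$$
Together with (5.2), this proves the second estimate. ∎

## 6. Proof of Theorem 1

Let $\varphi=\varphi_1-\varphi_2$ and $\kappa=e^{\varphi_1+\varphi_2}$, and fix $s\in(1/2,\alpha)$. Then $\varphi\in H^s$, and $\kappa$ multiplies $H^{s-1}$. So
$$Q=\nabla\cdot(\kappa\nabla\varphi)$$
is well defined and supported in $B_1$, with $\|Q\|_{H^{s-2}}\lesssim1$. Put $\varphi^t=\eta_t*\varphi$. Then $\nabla\cdot(\kappa\nabla\varphi^t)\to Q$ in $H^{-3/2}$ as $t\to0$.

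*Step 1: an integral identity.* For solutions $u,v$ as in (2.2), we claim that
$$\mathfrak B(u,v)=\langle Q,\chi uv\rangle.\tag{6.1}$$
Test the equation for $u$ with $(e^{-\varphi^t}-1)v$, and the equation for $v$ with $(e^{\varphi^t}-1)u$. With $\rho=\varphi-\varphi^t$, this gives
$$\begin{aligned}\mathfrak B(u,v)&=\int_B\gamma_1\nabla u\cdot\nabla(e^{-\varphi^t}v)-\gamma_2\nabla v\cdot\nabla(e^{\varphi^t}u)\\&=\int_B\kappa(e^\rho-e^{-\rho})\nabla u\cdot\nabla v-\int_B\kappa\nabla\varphi^t\cdot(e^\rho v\nabla u+e^{-\rho}u\nabla v).\end{aligned}$$
Here $\rho=O(t^\alpha)$ and $\nabla\varphi^t=O(t^{\alpha-1})$. So the right side equals $-\int\kappa\nabla\varphi^t\cdot\nabla(\chi uv)+O_{u,v}(t^{2\alpha-1})$. Since $\chi uv\in C_c^{1,\alpha}\subset H^{3/2}$, letting $t\to0$ proves (6.1).

*Step 2: estimating $Q$.* For $f$ as in Proposition 8, (6.1) gives
$$\langle Q,f\rangle=\sum_m\mathfrak B(u_m,v_m)-\Big\langle Q,\chi\Big(\sum_mu_mv_m-f\Big)\Big\rangle.$$
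Use (2.2) and take the supremum over such $f$ with $\|f\|_h=1$:
$$\|\hat Q/\varpi_h\|_{L^2(|k|\le1/h)}\le\varepsilon e^{Ch^{-p}}+Ch^{\alpha-1/2}\|\hat Q/\varpi_h\|_{L^2(\mathbb R^n)}.$$
The right side is finite. For small $h_0$ we absorb its low-frequency part and obtain
$$\|\hat Q/\varpi_h\|_{L^2(|k|\le1/h)}\le\varepsilon e^{Ch^{-p}}+Ch^{\alpha-1/2}\|\hat Q/\varpi_h\|_{L^2(|k|>1/h)}.\tag{6.2}$$

Put $\tau=1/h$, $\tau_0=1/h_0$, and
$$A(\tau)=\big\||k|^{-3/2}\hat Q\big\|_{L^2(|k|>\tau)}\lesssim\tau^{1/2-s}.$$
For $|k|\ge\tau/2$ we have $\varpi_h\asymp(|k|/\tau)^{3/2}$. So (6.2) implies
$$A(\tau/2)\le(1+C\tau^{1/2-\alpha})A(\tau)+\varepsilon e^{C\tau^p}\qquad(\tau\ge\tau_0).$$
The product of the factors $1+C\tau^{1/2-\alpha}$ over $\tau=2^j\tau_0$ converges. Iteration gives $A(\tau_0)\lesssim A(\tau)+\varepsilon e^{C\tau^p}$ for all $\tau\ge\tau_0$. The frequencies $|k|\le\tau_0$ are controlled by (6.2) with $h=h_0$. Therefore
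$$\|Q\|_{H^{-3/2}}\lesssim\tau^{1/2-s}+\varepsilon e^{C\tau^p}\qquad(\tau\ge\tau_0).$$

If $\varepsilon=0$, this gives $Q=0$. For small $\varepsilon>0$, choose $\tau$ with $C\tau^p=\frac12\log(1/\varepsilon)$. For other $\varepsilon$, use $\|Q\|_{H^{-3/2}}\lesssim1$. We get
$$\|Q\|_{H^{-3/2}}\lesssim\big(\log(2+1/\varepsilon)\big)^{-(s-1/2)/p}.\tag{6.3}$$

*Step 3: recovering $\varphi$.* Solve $\nabla\cdot(\kappa\nabla\psi)=\varphi$ with $\psi\in H_0^1(B)$. The energy and Schauder estimates give $\|\chi\psi\|_{H^{3/2}}\lesssim\|\varphi\|_\infty$. Test the equation with $\varphi^t$ and let $t\to0$:
$$\|\varphi\|_2^2=\langle Q,\chi\psi\rangle\lesssim\|Q\|_{H^{-3/2}}\|\varphi\|_\infty.$$
By Hölder continuity, $|\varphi|\ge\frac12\|\varphi\|_\infty$ on a ball of radius $\gtrsim\|\varphi\|_\infty^{1/\alpha}$. So $\|\varphi\|_2^2\gtrsim\|\varphi\|_\infty^{2+n/\alpha}$, and
$$\|\varphi\|_\infty\lesssim\|Q\|_{H^{-3/2}}^{\alpha/(n+\alpha)}.$$

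Combine this with (6.3). As $s\uparrow\alpha$, the exponent $\frac{\alpha(s-1/2)}{p(n+\alpha)}$ increases to $\frac{(2\alpha-1)^2}{4(n+\alpha)}$, so we can choose $s$ to make it at least $\delta$. The reduction in Section 2 changed $\gamma_2$ on $\Omega$ by at most $\min(\varepsilon,M)$, and this error is absorbed in the bound. This proves Theorem 1. ∎
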